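\documentclass[11pt,reqno]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumptions}{Assumptions}
\numberwithin{equation}{section}

\newcommand{\G}{\mathcal G_n}
\newcommand{\T}{\mathbb T_d}
\newcommand{\B}{\mathcal B}
\newcommand{\Lo}{\mathcal L}
\newcommand{\Cl}{\mathcal C}
\newcommand{\En}{\mathcal E_n}
\newcommand{\err}{\mathfrak e}
\newcommand{\hs}{h_\star}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\boldsymbol 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{\bf\large LEVEL-SET PERCOLATION OF THE GAUSSIAN FREE FIELD ON FINITE EXPANDERS: THE CRITICAL WINDOW}
\author{Claude}
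\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the critical window for level-set percolation of the zero-average Gaussian free field on every sequence of $d$-regular expanders, $d\ge3$, whose balls of logarithmic radius contain at most one cycle. On a graph with $N$ vertices the window has width of order $N^{-1/3}$. Inside it the largest components have size of order $N^{2/3}$ and, as the level decreases, their rescaled sizes converge to Aldous's standard multiplicative coalescent. The two scaling constants are explicit and depend only on $d$. The graphs are deterministic and need not have any symmetry. Together with the known subcritical and supercritical results, this shows that the phase transition found by Ab\"acherli and \v Cern\'y is of Erd\H os--R\'enyi type on their whole class of graphs.
\end{abstract}

\section{Introduction}

This article describes the birth of the giant component in the level sets of the zero-average Gaussian free field on large regular expanders that are locally almost trees. We show that near the threshold the sizes of the largest components have the same scaling limit as in the Erd\H os--R\'enyi graph, in spite of the long-range correlations of the field.

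The model was introduced by Ab\"acherli and \v Cern\'y \cite{AC2}. We keep their hypotheses, which go back to the work \cite{CTW} on the vacant set of random walk. Fix $d\ge3$.

\begin{assumptions}
There are $\alpha\in(0,1]$ and $\beta>0$ such that for every $n\ge1$
\begin{flalign}
\quad\bullet\ &\text{$\G$ is a connected $d$-regular graph on $N=N_n$ vertices, where $N_n\to\infty$,}&\label{A1}\\
\quad\bullet\ &\text{no ball of radius $R\coloneqq\lfloor\alpha\log_{d-1}N\rfloor$ contains more than one cycle,}&\label{A2}\\
\quad\bullet\ &\text{the second largest eigenvalue of the transition matrix $\mathsf P$ is at most $1-\beta$.}&\label{A3}
\end{flalign}
\end{assumptions}

\noindent Here $\mathsf P$ refers to simple random walk. Examples are regular expanders of logarithmic girth and, with high probability, random regular graphs. The zero-average Gaussian free field $\Psi$ is the centred Gaussian field on $\G$ whose covariance matrix $G$ annihilates the constants and inverts $\Id-\mathsf P$ on their orthogonal complement. We write
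\[
|\Cl^h_{(1)}|\ge|\Cl^h_{(2)}|\ge\cdots
\]
for the sizes of the connected components of $\{x\in\G:\Psi_x\ge h\}$, completed by zeros.

Let $\hs$ be the critical level for the Gaussian free field on the $d$-regular tree $\T$, which was characterised by Sznitman \cite{Szn}. It is shown in \cite{AC2} that for fixed $h>\hs$ all components have logarithmic size, and that for fixed $h<\hs$ a positive fraction of the vertices lies in components of polynomial size. A unique giant component for $h<\hs$ was then obtained by Conchon-Kerjan \cite{CK} on random regular graphs and by \v Cern\'y \cite{Cer} on deterministic expanders. These results leave open how one phase turns into the other. We answer this question (see Section~\ref{s:window}, Theorem~\ref{t:main}, for the precise statement):
\begin{equation}\label{e:informal}
\parbox{12.5cm}{there are deterministic levels $h_n=\hs+O(N^{-c})$ and explicit constants $a,b>0$, depending only on $d$, such that at level $h=h_n-btN^{-1/3}$ the sequence $aN^{-2/3}(|\Cl^h_{(i)}|)_{i\ge1}$ converges in law to the ordered excursion lengths of $W(u)+tu-u^2/2$ above its running minimum, $W$ being a Brownian motion.}
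\end{equation}
The convergence holds in $\ell^2$, and jointly for finitely many $t\in\mathbb R$. The limit is the one found by Aldous \cite{Ald} for the Erd\H os--R\'enyi graph.

To put this in context, the critical behaviour on the infinite tree was determined by \v Cern\'y and Locher \cite{CL}. On finite expanders, Goswami and Pal \cite{GP1,GP2} study the critical and supercritical phases for the field on the \emph{metric} graph. That model has its threshold at zero and satisfies exact identities, going back to \cite{Lup}, which have no counterpart for the discrete field. For the discrete field we do not know of an earlier published result giving the width of the window on any sequence of bounded-degree expanders. Critical windows are known on random regular graphs for Bernoulli percolation \cite{NP} and for the vacant set of random walk \cite{CT}, where one can generate the graph during the exploration. For Bernoulli percolation they are also known on transitive graphs satisfying a triangle or random walk condition \cite{BCHSS,Nac,HN}.

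We now explain the proof. On a deterministic graph, the approximation by the tree has an error $N^{-c}$, and $c$ is small when $\alpha$ is small. This error is far larger than the window, so one cannot follow an exploration of the critical components by comparing it with a branching process. The usual substitute is a diagrammatic analysis. It relies on the BK inequality, which is not available for $\Psi$, and normally also on transitivity.

We first split off an independent white noise from the field, as is done for sprinkling in \cite{DGRS,Cer}, and condition on the remainder. This gives independent site percolation in a correlated random environment whose fluctuations are of order one. The first main step shows that the environment does not localise long open paths. After slightly more than logarithmically many steps, the total weight of the paths between \emph{any} two vertices is at most $N^{-1+o(1)}$. Moreover, the weighted non-backtracking operator has an approximate fixed vector $r$, which can be read off from the tree.

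The second main step is a Liouville property (Lemma~\ref{l:liouville}): by expansion, every bounded approximate subsolution for this operator is polynomially close to a multiple of $r$. This takes the place of transitivity. It implies that, just above the window, any two large components $X,Y$ touch with a total rate close to $\kappa|X||Y|/N$, for an explicit constant $\kappa$ (Proposition~\ref{p:contacts}). The relative error is a fixed power of $N$, which does not deteriorate as we approach the window. We can therefore couple the merging of these components exactly with a multiplicative coalescent.

Several ideas are borrowed from Bernoulli percolation. Locating the window through the susceptibility is due to \cite{BCHSS}. Bounding long connections by the mixing of non-backtracking paths is due to \cite{HN}. Starting the coalescent from barely subcritical components follows \cite{BBSW} and the work \cite{BBN} on the hypercube.

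Section~\ref{s:notation} fixes the notation and recalls known facts. Section~\ref{s:env} contains the estimates on the environment. In Section~\ref{s:moments} we prove the Liouville property and compute moments of component sizes, and in Section~\ref{s:contacts} we count the contacts between large components. Section~\ref{s:window} states and proves the main theorem.

\section{Notation and known results}\label{s:notation}

Positive constants $c,C$, and constants $\lambda\in(0,1)$, depend only on $d,\alpha,\beta$ and may change from line to line. Numbered constants are fixed. All estimates are asserted for $n$ large enough.

All \emph{paths} are self-avoiding, and the length of a path is its number of edges. The outer vertex boundary of a set $X$ is $\partial X$, and $\overline X=X\cup\partial X$. A directed edge is written $e=(e^-,e^+)$ and its reversal $\bar e$. We say that $f$ \emph{follows} $e$ if $f^-=e^+$ and $f\ne\bar e$. The set of paths of length $j$ with first edge $e$ is $\mathcal P_j(e)$. For functions on directed edges we put
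\[
\|v\|=\frac1N\sum_e|v(e)|,\qquad [v,w]=\frac1N\sum_e v(\bar e)w(e).
\]

By \cite[Lemma 6.1]{CTW}, for $\ell\le R$ at most $(d-1)^{-(R-\ell)}N$ vertices have a cycle in their ball of radius $\ell$. Call a vertex \emph{tree-like} if its ball of radius $\lfloor R/2\rfloor$ is a tree. Thus all but $N^{1-c}$ vertices are tree-like.

By \eqref{A3}, the lazy kernel $\widetilde{\mathsf P}=(\Id+\mathsf P)/2$ satisfies $|\widetilde{\mathsf P}^t(x,y)-1/N|\le\lambda^t$. Consequently the number $n_\ell(x,y)$ of non-backtracking walks of length $\ell\ge1$ from $x$ to $y$ obeys
\begin{equation}\label{e:nb}
(d-1)^{-\ell}n_\ell(x,y)\le C\sum_{t=\ell}^{C\ell}\widetilde{\mathsf P}^t(x,y)\le C(\ell/N+\lambda^\ell).
\end{equation}
For the first inequality, lift the lazy walk to the universal cover. It visits the sphere of radius $\ell$ during $[\ell,C\ell]$ with probability at least $1/2$, and at each time its position is uniform given its distance from the start.

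\subsection{The critical operator on the tree}

The free field on $\T$ has covariance $(\Id-\mathsf P)^{-1}(x,y)=\frac{d-1}{d-2}(d-1)^{-\dist(x,y)}$. It is a tree-indexed Markov chain with stationary law $\nu=\mathcal N(0,\frac{d-1}{d-2})$, whose density we call $f_\nu$. Its transition operator is $QF(y)=\mathbb E F(\frac y{d-1}+Y)$, with $Y\sim\mathcal N(0,\frac d{d-1})$. Put
\[
L=(d-1)\one_{[\hs,\infty)}\,Q\,\one_{[\hs,\infty)}.
\]
By \cite[Section 3]{Szn}, summarised in \cite[Proposition 1.1]{AC1}, $L$ is a compact, self-adjoint, non-negative operator on $L^2(\nu)$. Its largest eigenvalue is simple and equal to $1$. The corresponding eigenfunction $\chi\ge0$ of unit norm is continuous and positive on $[\hs,\infty)$.

Let $\omega=\int\chi\,d\nu$. The operator $Q$ is bounded from $L^2(\nu)$ to $L^3(\nu)$ by Gaussian hypercontractivity, and $F\mapsto QF(\hs)$ is bounded on $L^2(\nu)$. Hence
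\begin{equation}\label{e:Lconv}
L^j1\to\omega\chi\quad\text{exponentially fast, in $L^3(\nu)$ and at the point $\hs$.}
\end{equation}
We define
\begin{equation}\label{e:constants}
\begin{gathered}
\mu_1=d\omega^2,\qquad \mu_2=d(d-1)\omega^2f_\nu(\hs)\chi(\hs)^2,\qquad
\mu_3=d(d-1)(d-2)\omega^3\!\int\chi^3d\nu,\\
\kappa=\mu_2/\mu_1^2,\qquad a=\mu_3^{1/3}/\mu_1,\qquad b=a^2/\kappa .
\end{gathered}
\end{equation}

\subsection{Splitting off a white noise}

The matrix $\Gamma(x,y)=G(x,y)+\frac1N-\frac14\one_{x=y}$ has its spectrum in $[\frac14,C]$. Let $\psi$ be centred Gaussian with covariance $\Gamma$, let $(\xi_x)$ be independent standard normal variables, independent of $\psi$, and set $\varphi=\psi+\frac12\xi$. Then we may take
\begin{equation}\label{e:zeta}
\Psi=\varphi-\zeta,\qquad\text{where }\zeta=\frac1N\sum_x\varphi_x\sim\mathcal N(0,1/N).
\end{equation}
We call $\psi$ the \emph{environment} and denote its law by $\mathbb P$. A vertex $x$ is \emph{open} at level $h$ if $\varphi_x\ge h$. Given $\psi$, the vertices are open independently with probabilities
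\[
p_x=p_x(h)=\Phi(2(\psi_x-h)),
\]
where $\Phi$ is the standard normal distribution function. We write $\dot p_x=-\partial_hp_x\in(0,1)$. The field on $\T$ splits in the same way, and its environment has covariance $\Gamma_{\T}=(\Id-\mathsf P)^{-1}-\frac14\Id$, a function of the distance.

We have $G=\frac12\sum_{t\ge0}(\widetilde{\mathsf P}^t-1/N)$. Comparing the terms $t\le\ell$ with those on the tree gives, whenever the ball of radius $\ell\le R$ around $x$ is a tree,
\begin{equation}\label{e:cov}
|\Gamma(x,y)-\Gamma_{\T}(\dist(x,y))|\le Ce^{-c\ell}\quad\text{for all }y.
\end{equation}
This will be combined with the following observation. Suppose that two centred Gaussian vectors of dimension $O(\ln N)$ have covariances with spectra in $[\frac14,C]$, whose entries differ by at most $\varepsilon\le(\ln N)^{-4}$. Comparing their densities on the Euclidean ball of radius $\ln N$ shows that, for $0\le F\le1$,
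\begin{equation}\label{e:density}
\mathbb EF=(1+O(\varepsilon\ln^3N))\,\mathbb E'F+O(e^{-c\ln^2N}).
\end{equation}
We also use Gaussian concentration for the Euclidean distance, in the form
\begin{equation}\label{e:conc}
\mathbb P[\psi\in\mathcal A]\;\mathbb P[\dist(\psi,\mathcal A)\ge t]\le e^{-ct^2}.
\end{equation}

\subsection{The multiplicative coalescent}

Let $\ell^2_\downarrow$ be the space of non-increasing, non-negative, square-summable sequences with the $\ell^2$ metric. In the multiplicative coalescent, blocks of masses $x$ and $y$ merge at rate $xy$. Aldous \cite{Ald} shows that this is a Feller process on $\ell^2_\downarrow$. He also constructs its standard version $(\mathbf Z(t))_{t\in\mathbb R}$, whose marginals are the excursion lengths in \eqref{e:informal}.

We use \cite[Proposition 4]{Ald}. Consider a sequence of finite initial states $(x_i)$ and of times $u$, and put $\Sigma_j=\sum_ix_i^j$. If
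\begin{equation}\label{e:aldous}
\Sigma_3/\Sigma_2^3\to1,\qquad u-1/\Sigma_2\to t,\qquad \max_ix_i/\Sigma_2\to0,
\end{equation}
then the state at time $u$ converges in law to $\mathbf Z(t)$ in $\ell^2_\downarrow$.

Finally, let $\mathbf x,\mathbf y$ list the sizes in two finite families of disjoint sets, each set of the first family being contained in a set of the second. The partial sums of $\mathbf y$ dominate those of $\mathbf x$. Summation by parts gives $\sum_ix_i(y_i-x_i)\ge0$, and so
\begin{equation}\label{e:major}
|\mathbf y-\mathbf x|_2^2\le|\mathbf y|_2^2-|\mathbf x|_2^2 .
\end{equation}

\section{The local picture of the environment}\label{s:env}

In this section we isolate the properties of $\psi$ on which the rest of the article is based. The \emph{weight} $p(\gamma)$ of a path is the product of $p_x$ over its interior vertices. Let $W_j(x,y)$ be the total weight of the paths of length $j$ from $x$ to $y$. For integers $m$ and $k$ to be chosen below, put
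\[
S(x,y)=\sum_{j=0}^kW_j(x,y),\qquad
\Lo(z)=\sum_{\mathfrak c}\ \sum_{x,y\in\mathfrak c}\ \prod_{v\in\mathfrak c\setminus\{z,x,y\}}p_v ,
\]
where $\mathfrak c$ runs over the cycles through $z$ of length at most $3k$. The weighted non-backtracking operator and its self-avoiding iterates are
\[
\B v(e)=p_{e^+}\sum_{f\text{ follows }e}v(f),\qquad
K_jv(e)=\sum_{\gamma\in\mathcal P_j(e)}p(\gamma)\,v(\text{last edge of }\gamma).
\]
Note that $[v,\B w]=[\B v,w]$. For $j=1,2,3$ let
\[
M_j(v)=\frac1N\sum_xw_j(x)\sum_{e_1,\dots,e_j}v(e_1)\cdots v(e_j),\qquad w_1=w_3=p,\quad w_2=\dot p,
\]
where the inner sum is over ordered tuples of distinct edges out of $x$. All these objects depend on $h$. We write $\B_\star$ for $\B$ at level $\hs$, and define once and for all
\[
r=K_{m+1}1\quad\text{at level }\hs .
\]

\begin{proposition}\label{p:env}
There exist $c_0\in(0,\frac1{20})$, deterministic sequences with $m+2\le k\le\ln^2N$ and $e^{\sqrt{\ln N}}\le A=N^{o(1)}$, and sets $\En$ with $\mathbb P[\psi\in\En]\to1$, such that the following holds for $\psi\in\En$ and all $h\in I\coloneqq[\hs-2N^{-c_0/2},\hs+2N^{-c_0/2}]$.
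\begin{enumerate}
\item[(a)] $\max_x|\psi_x|\le C\sqrt{\ln N}$.
\item[(b)] $\max_x\sum_yS(x,y)\le A$ and $\max_{x,y}W_k(x,y)\le A/N$. In particular $r\le A$.
\item[(c)] $\frac1N\sum_z\Lo(z)\le N^{-c_0}$.
\item[(d)] $\|\B_\star r-r\|\le N^{-c_0}$.
\item[(e)] $|M_j(r)-\mu_j|\le N^{-c}$ for $j=1,2,3$.
\item[(f)] Put $\eta=c_0/100$. All but $N^{1-c}$ vertices $u$ are \emph{good}, meaning that $p_u,\dot p_u\ge N^{-\eta}$ throughout $I$, and $r\ge N^{-\eta}$ on all directed edges incident to $u$.
\end{enumerate}
\end{proposition}

The proof rests on the fact that overlapping paths pay an exponential price.

\begin{lemma}\label{l:paths}
There is $\lambda\in(0,1)$ with the following property. Fix $j_0$, and let $(\gamma^i)$ be at most $j_0$ paths of length at most $j_0\ln N$. Let $H$ be the graph formed by their vertices and edges, $|H|$ its number of vertices, and $H_2$ the set of vertices lying on at least two of the paths. Then, uniformly in the paths, $H$ has $O(1)$ vertices of degree different from two, and at level $\hs$
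\[
\mathbb E\prod_ip(\gamma^i)\le N^{o(1)}(d-1)^{-|H|}\lambda^{|H_2|}.
\]
\end{lemma}

\begin{proof}
Consider first a path with $\ell$ vertices in $\T$. The expectation of $\prod p_x$ over its vertices is the probability that they are all open. This is at most $(d-1)^{1-\ell}$, because $L$ has norm one. For a large constant $M$ we have $\mathbb P[\sum\psi_x^2\ge M^2\ell/2]\le d^{-\ell}$. Outside this event at least half of the vertices have $\psi_x\le M$, hence $p_x\le1-c$. Therefore
\begin{equation}\label{e:segment}
\mathbb E\prod p_x\le C(d-1)^{-\ell},\qquad \mathbb E\prod p_x^2\le C(d-1)^{-\ell}\lambda^\ell .
\end{equation}

We reduce the lemma to this case. Let $\ell_0=\lceil C\ln\ln N\rceil$ with $C$ large. Cut the paths into $O(1)$ pieces of length at most $R/4$. For a piece $\pi$, take the ball of radius $R$ around its first vertex and make it a tree $\mathsf T_\pi$ by removing at most one edge. Mark the endpoints of this edge. Every piece within distance $\ell_0$ of $\pi$, including $\pi$ itself, splits into at most two geodesics of $\mathsf T_\pi$. For any two of these geodesics, possibly equal, mark the endpoints of their intersection or, if they are disjoint, of the shortest path between them. Doing this for all $\pi$ produces $O(1)$ marks.

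An unmarked vertex has degree two in $H$, which proves the first claim. If $v\in\pi$ is at distance more than $\ell_0$ from all marks, then the ball of radius $\ell_0$ around $v$ is a subtree of $\mathsf T_\pi$. Moreover, every piece meeting this ball coincides with $\pi$ inside it, since otherwise the ball would contain one of the endpoints just marked.

Delete the vertices of $H$ within distance $\ell_0$ of a mark. There are $O(\ell_0)$ of them, because a ball of radius $\ell_0$ that meets $\pi$ is covered by three balls of radius $2\ell_0$ in $\mathsf T_\pi$. What remains is a union of $O(\ell_0)$ segments, each contained in $H_2$ or disjoint from it. Delete $\ell_0$ further vertices at both ends of each segment. Now distinct segments are at distance more than $\ell_0$. Within a segment, the graph distance and the distance along the segment agree unless both exceed $\ell_0$.

By \eqref{e:cov} and \eqref{e:density}, we may replace the environment on these segments by independent environments on paths of $\T$. This costs a bounded factor and a superpolynomially small additive error. Apply \eqref{e:segment} to the segments and bound all other factors by one. Only $O(\ell_0^2)=o(\ln N)$ vertices were deleted, so the lemma follows.
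\end{proof}

\begin{proof}[Proof of Proposition \ref{p:env}]
Part (a) is a union bound. Recall that $|(\ln\Phi)'(y)|\le C(1+|y|)$. Given (a), the weight of a path of length $O(\ln^2N)$ therefore changes by a factor $1+o(1)$ over $I$. Also $p_x$ and $\dot p_x$ are Lipschitz in $h$. So it suffices to prove (b)--(e) at level $\hs$.

\emph{Proof of (b) and (c).} Fix an integer $q$, and let $k=\lceil C_q\ln N\rceil$. Expand $\mathbb EW_j(x,y)^q$, $j\le k$, as a sum over paths $\gamma^1,\dots,\gamma^q$. Let $H^i$ be the union of the paths before $\gamma^i$. Then $|H|=\sum_i|\gamma^i\setminus H^i|$ and $|H_2|\ge\frac1q\sum_i|\gamma^i\cap H^i|$. By Lemma~\ref{l:paths}, up to a factor $N^{o(1)}$, each vertex of $\gamma^i$ costs $(d-1)^{-1}$ if it is new and $\lambda^{1/q}$ if it lies in $H^i$.

Cut $\gamma^i$ at the endpoints of earlier paths and at the vertices of degree at least three in $H^i\cup\gamma^i$. There are $O(1)$ cuts and they lie in $H^i$. So there are $(\ln N)^{O(1)}$ choices for their positions and for the lengths of the parts. A part of length $\ell$ is of one of two kinds.
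\begin{itemize}
\item It follows $H^i$ through vertices of degree two. It is then determined by its first edge, and contributes at most $C\lambda^{\ell/q}$.
\item It has no interior vertex in $H^i$. Such parts contribute at most $C(\ell/N+\lambda^\ell)$ by \eqref{e:nb}.
\end{itemize}
The lengths add up to $j$. Hence the sum over $\gamma^i$ is at most $N^{o(1)}(1/N+\lambda^{j/q})$. If the endpoint $y$ is also summed over, the last part contributes at most $C$. For $C_q$ large we obtain
\begin{equation}\label{e:highmoments}
\mathbb EW_k(x,y)^q\le N^{-q+o(1)},\qquad \mathbb E\Big(\sum_yS(x,y)\Big)^q\le N^{o(1)}.
\end{equation}
Markov's inequality and a union bound give (b) with $A=N^{3/q}$, with high probability.

By Lemma~\ref{l:paths} and \eqref{e:nb}, the cycles of length $\ell$ contribute at most $N^{o(1)}(1/N+\lambda^\ell)$ to $\mathbb E\Lo(z)$. If $z$ is tree-like, only $\ell\ge R/2$ occurs. This proves (c), with an exponent independent of $q$. Letting $q$ tend to infinity slowly enough, and increasing $A$ if necessary, gives the required sequences $k$ and $A$.

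\emph{Proof of (d).} Take $m=\lfloor c_1\ln N\rfloor$ with $c_1$ small. The quantity $(\B_\star r-r)(e)^2$ and the summands of $M_j(r)$ are sums of at most $d^{Cm}$ terms bounded by one, each involving $O(m)$ vertices. For $c_1$ small, the vertices that are not tree-like thus contribute at most $N^{-c}$ to their averages. At tree-like vertices, \eqref{e:cov} and \eqref{e:density} show that their expectations agree with those on $\T$ up to $N^{-c}$.

Let $e^-$ be tree-like and put $D_i=\B_\star^{i+1}1-\B_\star^i1$. With $j=\lfloor\varepsilon m\rfloor$ and $i=m-j$,
\[
(\B_\star r-r)(e)=\sum_f\B_\star^j(e,f)D_i(f).
\]
Square this sum. The diagonal terms involve pairs of paths sharing at least $j$ vertices. By Lemma~\ref{l:paths} their total expectation is at most $N^{o(1)}\lambda^j$.

We evaluate a term $f\ne f'$ on $\T$. Let $Z_i(f)$ count the paths in $\mathcal P_i(f)$ all of whose vertices other than $f^-$ are open, so that $\B_\star^i1(f)=(d-1)\mathbb E[Z_i(f)\mid\psi]$. Put $F=\B_\star^j(e,f)\B_\star^j(e,f')\in[0,1]$. By independence given $\psi$, the expectation of our term equals
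\[
(d-1)^2\,\mathbb E\big[\mathbb E[F\mid\varphi]\,(Z_{i+1}-Z_i)(f)\,(Z_{i+1}-Z_i)(f')\big].
\]
The field $\psi-\varphi+\frac14(\Id-\mathsf P)\varphi$ is uncorrelated with $\varphi$, hence independent of it. So $\mathbb E[F\mid\varphi]$ depends only on $\varphi$ within distance one of the vertices appearing in $F$. In particular it involves no vertex beyond $f^+$ or $f'^+$. By the Markov property of $\varphi$, the two differences can be replaced by $L^i1-L^{i-1}1$, evaluated at $\varphi_{f^+}$ and at $\varphi_{f'^+}$. By the Cauchy--Schwarz inequality and \eqref{e:Lconv}, the expectation is at most $Ce^{-ci}$. There are at most $d^{2j}$ such terms. Choosing $\varepsilon$ small gives $\mathbb E\|\B_\star r-r\|\le N^{-c}$. We now fix $c_0$ so that (c) and (d) hold with high probability.

\emph{Proof of (e).} On $\T$, for distinct edges $e_i$ out of $x$, the Markov property gives
\[
\mathbb E[p_x\,r(e_1)\cdots r(e_j)]=\int(L^m1)^j\,d\nu,\qquad
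\mathbb E[\dot p_x\,r(e_1)r(e_2)]=f_\nu(\hs)\,\big(L^m1(\hs)\big)^2.
\]
In the second identity we used that $\dot p_x$ is the density of $\varphi_x$ at $\hs$ given $\psi$. So $\mathbb EM_j(r)=\mu_j+O(N^{-c})$ by \eqref{e:Lconv}. Each partial derivative of $M_j(r)$ with respect to $\psi$ is at most $d^{Cm}/N$ in absolute value. The Gaussian Poincar\'e inequality gives $\Var M_j(r)\le N^{-1/2}$ for $c_1$ small, and (e) follows.

\emph{Proof of (f).} The conditions on $p_u$ and $\dot p_u$ hold if $|\psi_u|\le c\sqrt{\eta\ln N}$, which fails with probability at most $N^{-c}$. For $r$ we use a concentration argument familiar from directed polymers \cite{CH}. Let $e^-$ be tree-like. Then $\mathbb Er(e)\ge c$ by \eqref{e:Lconv}, and $\mathbb Er(e)^2\le N^{o(1)}$ by \eqref{e:highmoments}. By the Paley--Zygmund inequality and a union bound, the set
\[
\mathcal A=\Big\{r(e)\ge c,\ \ \sum_{x\in\gamma}\psi_x^2\le C\ln N\text{ for all }\gamma\in\mathcal P_{m+1}(e)\Big\}
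\]
has probability at least $N^{-o(1)}$. Moving a distance $t\le\sqrt{\ln N}$ away from $\mathcal A$ changes each $\ln p(\gamma)$ by at most $Ct\sqrt{\ln N}$. With $t=c\eta\sqrt{\ln N}$, inequality \eqref{e:conc} gives $\mathbb P[r(e)<N^{-\eta}]\le N^{-c}$. Markov's inequality concludes the proof.
\end{proof}

\section{Component sizes in the barely subcritical phase}\label{s:moments}

From now on we fix $\psi\in\En$ and consider levels $h\in I$. We write $P=P_h$ and $E=E_h$ for the resulting independent percolation. All estimates are uniform in $\psi\in\En$, and $x\preceq y$ means $x\le A^Cy$. A superscript $D$ indicates that the vertices of the set $D$ are declared closed. Sums over $X$ or $Y$ run over open components, and $\Cl_x$ is the component of $x$, empty if $x$ is closed. The susceptibility
\[
s=s(h)=\frac1NE_h\sum_X|X|^2
\]
is smooth and strictly decreasing in $h$. Let $\delta>0$ be a small constant, to be fixed in Section~\ref{s:window}. \emph{The constants $c$ do not depend on $\delta$.} The main result of this section is the following.

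\begin{proposition}\label{p:moments}
One has $s(\hs+N^{-c_0/2})<N^{1/10}$ and $s(\hs-N^{-c_0/2})>N^{1/3}$. Uniformly over the levels with $N^{1/10}\le s\le N^{1/3-\delta}$,
\begin{equation}\label{e:ode}
-\partial_hs\ge cs^2,\qquad E\sum_X|X|^3=(1+o(1))\,a^3Ns^3 .
\end{equation}
\end{proposition}

\subsection{Diagrammatic bounds}

A path is \emph{passable} if its interior vertices are open. Let $T(x,y)$ be the probability that there is a passable path from $x$ to $y$. We write $x\Rightarrow y$ if there is one of length at least $k$. By Proposition~\ref{p:env}(b),(e) we have $s\ge\frac1N\sum_xp_x\ge c/A$. Cutting a long path after $k$ steps and using Proposition~\ref{p:env}(b) gives
\begin{equation}\label{e:T}
\sum_yT(x,y)\le A+\frac AN\sum_wd\,E|\Cl_w|\preceq s,\qquad
P[x\Rightarrow y]\le\frac AN\sum_wT(w,y)\preceq\frac sN .
\end{equation}
We use the BK inequality freely: the probability that increasing events occur on disjoint sets of vertices is at most the product of their probabilities. As in the tree-graph bound of \cite{AN}, $j$ connected vertices are joined by a tree consisting of $2j-3$ passable paths, possibly trivial, with disjoint interiors. So for $2\le j\le6$,
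\begin{equation}\label{e:tree}
E\sum_X|X|^j\preceq Ns^{2j-3},\qquad \Var\sum_X|X|^j\le E\sum_X|X|^{2j}.
\end{equation}
The variance bound holds because, given that $X$ is a component, the other components have law $P^{\overline X}$, which is dominated by $P$.

For $j=2,3$, let $\nabla_j(z)$ be the expected number of $(j-1)$-tuples of vertices other than $z$ that lie with $z$ on a cycle whose remaining vertices are open. The tuple and $z$ cut the cycle into arcs. If all arcs have length at most $k$, the contribution is bounded by $\Lo(z)$. Otherwise we apply the second bound of \eqref{e:T} to a long arc and the first to the others. Thus
\begin{equation}\label{e:nabla}
\nabla_j(z)\preceq\Lo(z)+s^j/N .
\end{equation}
Let $\Lambda(z)$ be the expected total size of those open components of $\G\setminus\{z\}$ which contain at least two neighbours of $z$. Every vertex of such a component is joined by a passable path to a cycle through $z$, so
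\begin{equation}\label{e:Lambda}
\Lambda(z)\preceq s\nabla_2(z)\preceq s\big(\Lo(z)+s^2/N\big).
\end{equation}

Finally, let $\Cl_e$ be the open component of $e^+$ in $\G\setminus\{e^-\}$, and put $\sigma(e)=E|\Cl_e|\preceq s$. Suppose that $e^+$ is open. Then $\Cl_e\setminus\{e^+\}$ is covered by the sets $\Cl_f$ with $f$ following $e$. It contains every such $\Cl_f$ in which $e^+$ has only one neighbour. Therefore, for every $D$,
\begin{equation}\label{e:onestep}
-d\Lambda(e^+)\le\sigma^D(e)-\B^D\sigma^D(e)\le1 .
\end{equation}
The same argument at a vertex gives
\begin{equation}\label{e:M1}
|M_1(\sigma)-s|\le1+\frac dN\sum_z\Lambda(z).
\end{equation}

\subsection{A Liouville property}

Call a function $v$ on directed edges a \emph{subsolution} if $0\le v\le1$ and $v\le\B v+N^{-c_0}$. Put $\langle v\rangle=M_1(v)/\mu_1$.

\begin{lemma}\label{l:liouville}
Every subsolution satisfies $\|v-\langle v\rangle r\|\le N^{-c}$.
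\end{lemma}

\begin{proof}
Let $\varepsilon=N^{-c_0/2}$. Since $h\in I$, we have $v\le\B_\star v+C\varepsilon$. On the other hand $[r,\B_\star v-v]=[\B_\star r-r,v]\le N^{-c_0}$. Hence
\begin{equation}\label{e:defect}
[r,\mathfrak d]\preceq\varepsilon,\qquad\text{where }\mathfrak d=|\B_\star v-v|+|\B_\star r-r| .
\end{equation}
With the convention $0/0=0$, set
\[
U=\frac v{v+r},\qquad \widehat U=\frac{\B_\star v}{\B_\star v+\B_\star r},\qquad w=\frac{vr}{v+r}=(v+r)U(1-U).
\]
The number $\widehat U(e)$ is the average of $U(f)$ over the edges $f$ following $e$, with weights $(v+r)(f)$. This gives the identity
\[
\Big(\frac{\B_\star v\;\B_\star r}{\B_\star v+\B_\star r}-\B_\star w\Big)(e)
=p_{e^+}(\hs)\sum_{f\text{ follows }e}(v+r)(f)\,\big(U(f)-\widehat U(e)\big)^2\eqqcolon V(e).
\]
The map $(x,y)\mapsto xy/(x+y)$ is $1$-Lipschitz in each variable, so $V\le w-\B_\star w+\mathfrak d$. As $0\le w\le1$, pairing with $r$ gives $[r,V]\preceq\varepsilon$. We also have $(v+r)|U-\widehat U|\le\mathfrak d$.

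We use these two bounds and \eqref{e:defect} when $e^+$ is good, and $0\le U\le1$ otherwise. This yields
\[
\frac1N\sum_e\sum_{f\text{ follows }e}(U(e)-U(f))^2\preceq N^{3\eta}\varepsilon+N^{-c}.
\]
Let $F(x)$ be the average of $U$ over the edges out of $x$. Since $d\ge3$, any two of these edges follow a common edge. So both $U(e)-F(e^-)$ and $U(e)-F(e^+)$ have mean square at most $N^{-c}$. The spectral gap \eqref{A3}, applied to $F$, gives a constant $u\in[0,1]$ with $\|U-u\|\le N^{-c}$.

Multiplying by $v+r$, we get $\|(1-u)v-ur\|\le N^{-c}$. Since $\|v\|\le d$ and $\|r\|\ge M_1(r)\ge c$, this forces $1-u\ge c$. Thus $v$ is within $N^{-c}$ of a bounded multiple of $r$. Applying $M_1$ and Proposition~\ref{p:env}(e) identifies the multiple.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:moments}]
Let $h=\hs\pm N^{-c_0/2}$. Then
\[
[r,\sigma-\B\sigma]=\frac1N\sum_u\big(p_u(\hs)-p_u(h)\big)\sum_{e_1,e_2}r(e_1)\sigma(e_2)-[\B_\star r-r,\sigma],
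\]
where $e_1,e_2$ are distinct edges out of $u$. We have $\sum_e\sigma(e)\ge Ns/2$, and the edges out of vertices that are not good contribute $o(Ns)$ to this sum. By Proposition~\ref{p:env}(d),(f) it follows that $\pm[r,\sigma-\B\sigma]\ge N^{-2c_0/3}s$. For the upper sign, \eqref{e:onestep} gives $s\preceq N^{2c_0/3}$. For the lower sign, \eqref{e:onestep} and \eqref{e:Lambda} give $N^{-2c_0/3}\preceq N^{-c_0}+s^2/N$. This proves the first two claims.

Now let $N^{1/10}\le s\le N^{1/3-\delta}$. By \eqref{e:onestep}, $\sigma/(A^Cs)$ is a subsolution. Lemma~\ref{l:liouville} and \eqref{e:M1} give $\|\sigma-sr/\mu_1\|\le sN^{-c}$. Hence
\begin{equation}\label{e:Msigma}
M_2(\sigma)=(1+o(1))\kappa s^2,\qquad M_3(\sigma)=(1+o(1))a^3s^3 .
\end{equation}
Let $e_1,\dots,e_j$ be distinct edges out of $z$, with $j\in\{2,3\}$. Let $\mathcal I$ be the event that each $\Cl_{e_i}$ contains exactly one neighbour of $z$. We claim that
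\begin{equation}\label{e:branches}
E\Big[\prod_i|\Cl_{e_i}|;\,\mathcal I\Big]\ge\prod_i\sigma(e_i)-A^Cs^j\big(\Lo(z)+s^3/N\big).
\end{equation}
Given $\Cl_{e_1}=Y\neq\emptyset$, the expectation of $|\Cl_{e_2}|\one\{\Cl_{e_2}\ne Y\}$ is $\sigma^{\overline Y}(e_2)$. Cutting a path at its first visit to $\overline Y\setminus\{z\}$ shows that $\sigma(e_2)-\sigma^{\overline Y}(e_2)\preceq s\,\mathcal R(Y)$. Here $\mathcal R(Y)$ is the expected number of $y\in\overline Y$ reached by a passable path that starts with $e_2$ and has no interior vertex in $\overline Y$.

The configuration outside $\overline Y$ is not affected by the conditioning, so we may realise this path in the same configuration as $Y$. It then closes a cycle through $z$ and $y$, and each vertex of $Y$ is joined to this cycle by a passable path. Thus $E[|\Cl_{e_1}|\mathcal R(\Cl_{e_1})]\preceq s\nabla_3(z)$. For $j=3$, condition next on the first two components and apply the same bound to each of them; the size of the other one costs a factor $\preceq s$. This proves \eqref{e:branches} with $\mathcal I$ replaced by the event that the components are distinct. Imposing $\mathcal I$ costs a further $\preceq s^{j-1}\Lambda(z)$, and the claim follows.

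By Russo's formula,
\[
-N\partial_hs\ge\sum_z\dot p_z\sum_{e_1,e_2}E\big[|\Cl_{e_1}||\Cl_{e_2}|;\,\mathcal I\big]\ge N\big(M_2(\sigma)-o(s^2)\big).
\]
For the third moment, consider three connected vertices and their median in a spanning tree of their component. The triples containing their median contribute $\preceq Ns^2$. The others contribute at most $NM_3(\sigma)$ by the BK inequality. Conversely, at most one vertex $z$ separates three connected vertices from each other. So \eqref{e:branches} gives the lower bound $N(M_3(\sigma)-o(s^3))$. Now \eqref{e:ode} follows from \eqref{e:Msigma}.
\end{proof}

\subsection{Small components}

Proposition~\ref{p:moments} allows us to define the level $h_0=h_0(\psi)$ and the interval $J\subset I$ by
\begin{equation}\label{e:h0}
s(h_0)=N^{1/3-\delta},\qquad J=[h_0-N^{-1/3+2\delta},h_0].
\end{equation}
The critical window will lie inside $J$. The next lemma uses a change of measure along an exploration, a standard device in Bernoulli percolation (see e.g.~\cite{Hut}).

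\begin{lemma}\label{l:tail}
For $h\in J$, $N^{1/3}\le\ell\le N^{2/3-4\delta}$ and all $x,y,D$,
\[
P^D[|\Cl_x|\ge\ell]\preceq\ell^{-1/2},\quad
E^D[|\Cl_x|;|\Cl_x|<\ell]\preceq\ell^{1/2},\quad
P^D[x\Rightarrow y,\,0<|\Cl_x|<\ell]\preceq\ell^{1/2}/N .
\]
Moreover, $s(h)\preceq N^{1/3+4\delta}$ on $J$.
\end{lemma}

\begin{proof}
Let $h'=h_0+\ell^{-1/2}$. Integrating \eqref{e:ode} gives $s(h')\le C\ell^{1/2}$. So the three bounds hold at level $h'$, by \eqref{e:T} and Markov's inequality.

Explore $\Cl_x$ until it is exhausted or has at least $\ell$ vertices. This examines at most $C\ell$ of the variables $\xi_z$. Passing from $h'$ to $h$ shifts each of them by at most $4\ell^{-1/2}$, so the likelihood ratio has $q$-th moment at most $e^{Cq^2}$. H\"older's inequality with $q=\sqrt{\ln N}$ gives $P^D_h[\mathcal A]\preceq P^D_{h'}[\mathcal A]+N^{-2}$ for every event $\mathcal A$ determined by the exploration. This transfers the three bounds to level $h$.

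For the last claim, take $\ell=N^{2/3-4\delta}$. Removing a suitable edge from a spanning tree splits a component $X$ with $|X|\ge\ell$ into two connected sets of size at least $|X|/(2d)$. By the BK inequality,
\[
E\sum_{|X|\ge\ell}|X|^2\le4d^2\Big(\sum_xP[|\Cl_x|\ge\ell/(2d)]\Big)^2\preceq N^2/\ell .
\]
The smaller components contribute $\preceq N\ell^{1/2}$.
\end{proof}

\section{Contacts between large components}\label{s:contacts}

Throughout this section $h=h_0$. When the level is lowered, a closed vertex $z$ opens at rate
\[
\rho_z=\dot p_z/(1-p_z)\le C\sqrt{\ln N}.
\]
Let $n_z(X)$ be the number of neighbours of $z$ in $X$. For distinct components put
\[
\Delta(X,Y)=\sum_z\rho_z\,n_z(X)\,n_z(Y).
\]
Only closed vertices contribute to this sum. We show that $\Delta$ is of rank one to leading order.

\begin{proposition}\label{p:contacts}
With $P$-probability $1-o(1)$, all distinct components $X,Y$ with sizes in $[N^{1/2},N^{2/3}]$ satisfy
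\[
\big|\Delta(X,Y)-\kappa|X||Y|/N\big|\le N^{1/3-c}.
\]
\end{proposition}

We will condition on $Y$ and prove a law of large numbers for $X$. Since $\partial Y$ is a sparse set, this requires a pointwise form of Lemma~\ref{l:liouville}.

The symbol $\err$ denotes a non-negative function on the vertices which depends only on $\psi$ and whose average is at most $N^{-c}$. It may change from line to line. This class of functions is stable under sums, under multiplication by $A$, and under the symmetric kernel $S$. It contains $\Lo$, $\Lambda/s$, the constants $N^{-c}$, and $z\mapsto\sum_{e^-=z}|\B r-r|(e)$.

Let $\tau(e,e')$ be the probability that there is a passable path of length greater than $k$ with first edge $e$ and last edge $\bar e'$. Let $\mathcal H_D(e)$ be the total weight of the paths of length at most $k$ that start with $e$, end in $D$, and have no interior vertex in $D$.

\begin{lemma}\label{l:pointwise}
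For all $D$ with $|D|\le N^{3/4}$ and all $e,e'$,
\begin{align}
\sigma^D(e)&\ge\frac{s^D}{\mu_1}\,r(e)-s\,\err(e^-)-A^Cs\,\mathcal H_D(e),\label{e:lower}\\
\tau^D(e,e')&\le\frac{s^D}{N\mu_1^2}\,r(e)r(e')+\frac sN\big(\err(e^-)+\err(e'^-)\big).\label{e:upper}
\end{align}
\end{lemma}

\begin{proof}
Since $K_1$ is the identity, for $v\ge0$ we have
\begin{equation}\label{e:telescope}
v-K_k^Dv=\sum_{j=1}^{k-1}K_j^D(v-\B^Dv)+\sum_{j=1}^{k-1}(K_j^D\B^D-K_{j+1}^D)v .
\end{equation}
The last sum collects the walks whose final step closes a cycle. Its value at $e$ lies between $0$ and $2k(\max v)(S\Lo)(e^-)$. To bound the first sum, note that
\[
|K_j^Dw(e)|\le\sum_xS(e^-,x)\sum_{f^-=x}|w(f)|\quad\text{for }j\le k .
\]
Taking $D=\emptyset$, we obtain $|K_kr-r|(e)\le\err(e^-)$, and $v(e)\le K_kv(e)+\err(e^-)$ for every subsolution $v$. By Proposition~\ref{p:env}(b), $|K_kw|\le A\|w\|$ pointwise. Together with Lemma~\ref{l:liouville}, this shows that every subsolution satisfies
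\begin{equation}\label{e:pointwise}
|K_kv(e)-\langle v\rangle r(e)|\le\err(e^-),\qquad v(e)\le\langle v\rangle r(e)+\err(e^-),
\end{equation}
with $\err$ independent of $v$.

Apply \eqref{e:telescope} to $\sigma^D$ and use the lower bound in \eqref{e:onestep}. Then cut the paths at their first interior vertex in $D$. This gives
\[
\sigma^D(e)\ge K_k^D\sigma^D(e)-s\,\err(e^-)\ge K_k\sigma^D(e)-s\,\err(e^-)-A^Cs\,\mathcal H_D(e).
\]
The function $\sigma^D/(A^Cs)$ is a subsolution, and $M_1(\sigma^D)\ge s^D-1$. So \eqref{e:lower} follows from the first bound in \eqref{e:pointwise}.

By \eqref{e:T} we have $\tau^D\preceq s/N$. Removing the first edge of the path gives $\tau^D(\cdot,e')\le\B\tau^D(\cdot,e')+A/N$. Hence $N\tau^D/(A^Cs)$ is a subsolution in each variable, and so is its $\langle\cdot\rangle$-average over the other variable. Applying the second bound in \eqref{e:pointwise} twice gives \eqref{e:upper}, with $s^D$ replaced by
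\[
\frac1N\sum_{f,f'}p_{f^-}p_{f'^-}\tau^D(f,f').
\]
The terms with $f^-\in D$ or $f'^-\in D$ contribute $\preceq|D|s/N$. The other terms count connected pairs $(x,y)=(f^-,f'^-)$. A pair is counted more than once only if $y$ lies in a component of $\G\setminus\{x\}$ containing two neighbours of $x$, or vice versa. So the displayed quantity is at most $s^D+\frac CN\sum_z\Lambda(z)+sN^{-c}$, which proves \eqref{e:upper}.
\end{proof}

For a function $g\ge0$ on directed edges, write
\[
|g|=\sum_eg(e),\qquad g(X)=\sum_eg(e)\one\{e^+\in X,\ e^-\text{ closed}\}.
\]

\begin{lemma}\label{l:lln}
Let $|D|\le N^{3/4}$ and $0\le g\preceq1$. Put $\bar g=(N\mu_1)^{-1}\sum_eg(e)(1-p^D_{e^-})r(e)$. Then
\[
E^D\sum_{|X|\ge\sqrt N}\big(g(X)-\bar g|X|\big)^2\preceq|g|N^{-1/4}+|g|N^{-2/3}\sum_eg(e)\big(\err(e^-)+\mathcal H_D(e)\big).
\]
\end{lemma}

\begin{proof}
Let $g_x=\sum_{e^+=x}g(e)\one\{e^-\text{ closed}\}$. The square is the sum of $(g_x-\bar g)(g_y-\bar g)$ over $x,y\in X$. The numbers $|g_x-\bar g|$ have deterministic upper bounds which are $\preceq1$ and whose sum is $\preceq|g|$. Call a pair of vertices in the same component \emph{near} if their distance within the component is less than $k$, and \emph{far} otherwise.

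Suppose that a path of length less than $k$ lies in a component of size at least $\sqrt N$. After removing the path, one of its neighbours has a component of size at least $\sqrt N/(2dk)$. By Proposition~\ref{p:env}(b) and Lemma~\ref{l:tail}, the near pairs in our sum thus contribute $\preceq|g|N^{-1/4}$.

By the same lemma, the far pairs in components of size less than $\sqrt N$ have expected total absolute weight $\preceq|g|^2N^{-3/4}$. This is absorbed in the term containing $\err$. It therefore remains to bound the expected sum over the far pairs in \emph{all} components. We expand it as $F_2-2\bar gF_1+\bar g^2F_0$, where $F_i$ contains $i$ factors $g_x$.

Clearly $F_0\le Ns^D$. As $\Cl_e$ is independent of the state of $e^-$,
\[
F_1\ge\sum_eg(e)(1-p^D_{e^-})\big(\sigma^D(e)-A\big).
\]
The event defining $\tau^D(e,e')$ does not depend on the states of $e^-$ and $e'^-$. Bounding the terms with $e^-=e'^-$ by \eqref{e:T}, we get
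\[
F_2\le\sum_{e,e'}g(e)g(e')(1-p^D_{e^-})(1-p^D_{e'^-})\tau^D(e,e')+A^C|g|s/N .
\]
Now insert Lemma~\ref{l:pointwise}. The leading terms are $N\bar g^2s^D$, $-2N\bar g^2s^D$ and $N\bar g^2s^D$, and they cancel. The errors have the stated form, since $\bar g\preceq|g|/N$ and $s\le N^{1/3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:contacts}]
Condition on a set $Y$ with $|Y|\le N^{2/3}$ being a component. The other components then have law $P^{\overline Y}$. On directed edges define
\[
g_Y(z,u)=\one\{z\in\partial Y\}\,\rho_z\,n_z(Y\setminus\{u\}),\qquad
g_0(z,w)=\rho_z\sum_{u\sim z,\,u\ne w}r(z,u).
\]
Then $g_Y(X)=\Delta(X,Y)$ and $|g_Y|\preceq|Y|$. With $D=\overline Y$ we have $\bar g_Y=g_0(Y)/(N\mu_1)$. Apply Lemma~\ref{l:lln} and sum over $Y$. For sums over distinct components with sizes in $[N^{1/2},N^{2/3}]$, and using Lemma~\ref{l:tail} for the first term, we obtain
\begin{equation}\label{e:sumY}
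\begin{split}
&E\sum_{X\ne Y}\Big(\Delta(X,Y)-\frac{|X|\,g_0(Y)}{N\mu_1}\Big)^2\\
&\qquad\preceq N^{1/2}+N^{-2/3}\sum_z\sum_{e_1,e_2}E\Big[|\Cl_{e_1}|\big(\err(z)+\mathcal H_{\overline{\Cl_{e_1}}}(e_2)\big)\Big],
\end{split}
\end{equation}
where $e_1,e_2$ are distinct edges out of $z$.

Consider a path $\gamma$ counted by $\mathcal H_{\overline{\Cl_{e_1}}}(e_2)$, with endpoint $y$. There is a passable path from $z$ to $y$ through $\Cl_{e_1}$ which forms a cycle with $\gamma$. Each vertex of $\Cl_{e_1}$ is joined to some vertex $x$ of this path, and summing over it costs a factor $\preceq s$. If the arcs from $z$ to $x$ and from $x$ to $y$ both have length at most $k$, the remaining sum is at most $2\Lo(z)$. Otherwise it is $\preceq s^2/N$, by \eqref{e:T} and because the paths $\gamma$ have total weight at most $A$. The expectation on the right of \eqref{e:sumY} is thus at most $s\,\err(z)$. So \eqref{e:sumY} is at most $N^{2/3-c}$.

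Next apply Lemma~\ref{l:lln} to $g_0$ with $D=\emptyset$. Here $\bar g_0=M_2(r)/\mu_1=\kappa\mu_1+O(N^{-c})$, and
\[
E\sum_{|Y|\ge\sqrt N}\big(g_0(Y)-\bar g_0|Y|\big)^2\le N^{4/3-c}.
\]
Markov's inequality, applied to the two sums, completes the proof.
\end{proof}

\section{Components in the critical window}\label{s:window}

We can now prove \eqref{e:informal}. Recall the constants $a,b$ from \eqref{e:constants} and the standard multiplicative coalescent $\mathbf Z$.

\begin{theorem}\label{t:main}
Let $d\ge3$ and assume \eqref{A1}--\eqref{A3}. There are deterministic levels $h_n=\hs+O(N_n^{-c})$ such that the $\ell^2_\downarrow$-valued process
\[
t\longmapsto aN_n^{-2/3}\Big(\big|\Cl_{(i)}^{\,h_n-btN_n^{-1/3}}\big|\Big)_{i\ge1},\qquad t\in\mathbb R,
\]
converges to $\mathbf Z$ in the sense of finite-dimensional distributions.

In particular, for a sequence of levels $h$, the ratio $|\Cl^h_{(1)}|/N_n^{2/3}$ tends in probability to $0$ if $N_n^{1/3}(h-h_n)\to\infty$, and to $\infty$ if $N_n^{1/3}(h-h_n)\to-\infty$.
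\end{theorem}

Two more lemmas are needed. The first shows that the environment does not move the window. Let $\bar h_0$ be a median of $h_0(\psi)$ conditionally on $\psi\in\En$, and set
\begin{equation}\label{e:hn}
h_n=\bar h_0-\kappa^{-1}N^{-1/3+\delta}.
\end{equation}
By Proposition~\ref{p:moments}, $h_n=\hs+O(N^{-c_0/2})$.

\begin{lemma}\label{l:centre}
With $\mathbb P$-probability $1-o(1)$, one has $\psi\in\En$ and $|h_0(\psi)-\bar h_0|\le CN^{-1/3-\delta/4}$.
\end{lemma}

\begin{proof}
By \eqref{e:conc}, with high probability $\psi$ is within Euclidean distance $\ln\ln N$ of both $\En\cap\{h_0\le\bar h_0\}$ and $\En\cap\{h_0\ge\bar h_0\}$. It thus suffices to compare two environments $\psi,\psi'\in\En$ at most this far apart. Assume that $h\coloneqq h_0(\psi)\ge h_0(\psi')$.

At level $h$ both susceptibilities are at most $N^{1/3-\delta}$. By \eqref{e:tree}, in either environment $\frac1N\sum_X|X|^2$ is within $N^{1/3-9\delta/4}$ of its mean, except with probability $N^{-\delta/3}$. Passing from one environment to the other shifts $\xi$ by a vector of norm at most $2\ln\ln N$. So $P'[\mathcal A]\le N^{o(1)}P[\mathcal A]^{1/2}$ for every event $\mathcal A$. Consequently the two means differ by at most $2N^{1/3-9\delta/4}$.

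In the environment $\psi'$, the susceptibility thus decreases by at most this amount between $h_0(\psi')$ and $h$. By \eqref{e:ode} it decreases there at rate at least $cN^{2/3-2\delta}$. Hence $h-h_0(\psi')\le CN^{-1/3-\delta/4}$.
\end{proof}

Fix $\psi\in\En$ again, and couple all levels through $\xi$. We call the components at level $h_0$ \emph{blocks}. A block is \emph{large} if its size is at least
\[
\ell_1=N^{2/3-26\delta},
\]
and \emph{small} otherwise. For $h\in J$, join two large blocks if they have a common neighbour that is open at level $h$. This groups the large blocks into classes. Let $\mathbf Y(h)$ list the numbers of vertices in these classes, and let $\mathbf X(h)$ list the sizes of the components of $\{\varphi\ge h\}$. Both lists are ordered and multiplied by $aN^{-2/3}$. The second lemma shows that small blocks can be ignored.

\begin{lemma}\label{l:dust}
Uniformly in $h\in J$, one has $E|\mathbf X(h)-\mathbf Y(h)|_2^2\preceq N^{-\delta}$.
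\end{lemma}

\begin{proof}
By \eqref{e:major}, we must count the pairs $(x,y)$ that are connected at level $h$ but do not lie in the same class. Call a vertex \emph{new} if it is open at level $h$ and closed at level $h_0$. Join $x$ to $y$ by a path of open vertices that meets each block in at most one interval. One of the following must occur:
\begin{enumerate}
\item[(i)] the path lies in one small block;
\item[(ii)] an endpoint is new, or is joined to a new vertex through one small block;
\item[(iii)] two new vertices on the path are consecutive, or are separated only by one small block.
\end{enumerate}
Let $\varepsilon=N^{-1/3+2\delta}$. Given that $X$ is a block, the states at level $h$ of the vertices outside $X$ are independent and dominated by $P_h$. Each vertex of $\partial X$ is new with conditional probability $\preceq\varepsilon$. The remaining one or two parts of the path avoid $X$ and are disjoint. By the BK inequality and \eqref{e:T}, summing over the endpoint of each of them costs a factor $\preceq s(h)$. The cases without a small block are bounded in the same way.

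By Lemma~\ref{l:tail}, $\varepsilon s(h)\preceq N^{6\delta}$. The expected number of pairs is therefore
\[
\preceq\Big(N+E_{h_0}\sum_{|X|<\ell_1}|X|^2\Big)\big(1+\varepsilon s(h)\big)^2\preceq N^{1+12\delta}\ell_1^{1/2}=N^{4/3-\delta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix a sequence of environments satisfying the conclusion of Lemma~\ref{l:centre}.

\emph{The initial state.} Let $x_i=aN^{-2/3}|X_i|$, where the $X_i$ are the large blocks. Recall that $s(h_0)=N^{1/3-\delta}$. By \eqref{e:tree} and \eqref{e:ode}, the sums $\sum|X|^2$ and $\sum|X|^3$ over all blocks have relative standard deviation $\preceq N^{-3\delta/2}$. By Lemma~\ref{l:tail}, the small blocks contribute a fraction $\preceq N^{-12\delta}$ of their expectations. Also $E\sum|X|^4\preceq N^{8/3-5\delta}$. So with high probability
\begin{equation}\label{e:initial}
\Sigma_2=a^2N^{-\delta}\big(1+O(N^{-5\delta/4})\big),\qquad
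\Sigma_3=(1+o(1))a^6N^{-3\delta},\qquad
\max_ix_i\le N^{-9\delta/8}.
\end{equation}
In particular $1/\Sigma_2=a^{-2}N^\delta+o(1)$, all blocks have size at most $N^{2/3}$, and there are at most $N^{52\delta}$ large blocks.

\emph{The merging rates.} Call a vertex \emph{exceptional} if it is closed at level $h_0$ and has at least three neighbours in large blocks, not all in the same block. Either three different large blocks are adjacent to it, or one is adjacent twice and another one at least once. Condition on the blocks successively, and use Lemma~\ref{l:tail} and \eqref{e:Lambda}. The expected number of exceptional vertices is
\[
\preceq N\ell_1^{-3/2}+\ell_1^{-1/2}\sum_z\Lambda(z)/\ell_1\preceq N^{1/3-c+39\delta}.
\]
For $\delta$ small, with high probability there are at most $N^{1/3-c/2}$ of them, and none of them opens during $J$.

Every other closed vertex is adjacent to at most one pair of large blocks. Given the configuration at level $h_0$, the pairs $\{X,Y\}$ are therefore joined through these vertices independently of each other. As $h$ decreases, this happens at rate $\sum_z\rho_z(h)$, summed over the non-exceptional common neighbours of $X$ and $Y$. We have $|\partial_h\ln\rho_z|\le C\sqrt{\ln N}$. So by Proposition~\ref{p:contacts}, with high probability all these rates are within $N^{1/3-c}$ of $\kappa|X||Y|/N$ throughout $J$.

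Realise the joining levels as first points of Poisson processes with these intensities. We can couple them with Poisson processes of intensities $\kappa|X||Y|/N$ so that all of them agree on $J$, except with probability at most
\[
N^{104\delta}\cdot N^{-1/3+2\delta}\cdot N^{1/3-c}.
\]
We now fix $\delta$ so small that this tends to zero and the previous requirements are met.

Since $\kappa|X_i||X_j|/N=x_ix_jN^{1/3}/b$, with high probability $\mathbf Y(h)$ coincides for all $h\in J$ with a multiplicative coalescent started from $(x_i)$ and observed at time $u=(h_0-h)N^{1/3}/b$.

\emph{Passing to the limit.} Put $h(t)=h_n-btN^{-1/3}$, and let $t_n\to t$. By \eqref{e:hn} and Lemma~\ref{l:centre}, the level $h(t_n)$ lies in $J$ and corresponds to the time $u=a^{-2}N^\delta+t+o(1)$. By \eqref{e:initial}, the conditions \eqref{e:aldous} hold. Together with Lemma~\ref{l:dust}, this shows that $\mathbf X(h(t_n))$ converges in law to $\mathbf Z(t)$. The Markov and Feller properties of the coalescent give joint convergence of $\mathbf X(h(t))$ for finitely many $t$. The sequence of environments was arbitrary within sets of probability $1-o(1)$, so these statements remain true after averaging over $\psi$.

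It remains to return from $\varphi$ to $\Psi$. Put $t_\pm=t\pm N^{-1/10}$. By \eqref{e:zeta}, with high probability both $\{\Psi\ge h(t)\}$ and $\{\varphi\ge h(t)\}$ lie between $\{\varphi\ge h(t_-)\}$ and $\{\varphi\ge h(t_+)\}$. The variables $|\mathbf X(h(t_-))|_2^2\le|\mathbf X(h(t_+))|_2^2$ have the same limit law, so their difference tends to zero in probability. By \eqref{e:major}, the rescaled component sizes of $\{\Psi\ge h(t)\}$ differ from $\mathbf X(h(t))$ by $o(1)$ in $\ell^2$, in probability. This proves the convergence.

The last assertion follows by monotonicity in the level, since the largest entry of $\mathbf Z(t)$ tends in probability to $0$ as $t\to-\infty$ and to $\infty$ as $t\to\infty$.
\end{proof}

\begin{remark}
The centre $h_n$ is defined through the susceptibility of $\G$, and we prove only that $h_n-\hs=O(N^{-c})$. When $\alpha$ is small, cycles of logarithmic length could plausibly shift the threshold by much more than $N^{-1/3}$. We leave open for which graphs one may take $h_n=\hs$; compare the condition of \cite{Nac} for Bernoulli percolation. We have also considered only the sizes of the components. One expects that, with distances rescaled by $N^{-1/3}$, they converge as metric spaces to the limit of the critical Erd\H os--R\'enyi graph. Proposition~\ref{p:contacts} provides the kind of input that is used for this purpose in \cite{BBSW,BBN}.
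\end{remark}

\end{document}
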